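\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\two}{\xrightarrow{2}}

\title[Monochromatic regular simplices of full dimension]{Every two-coloring of $\E^n$, $n\ge 3$, contains a monochromatic unit regular $n$-simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus observed that the plane can be two-colored with no monochromatic unit equilateral triangle, and conjectured that no triangle of another shape can be avoided. We show that the equilateral exception disappears in all higher dimensions: for $n\ge3$, every two-coloring of $n$-dimensional space, measurable or not, contains a monochromatic unit regular $n$-simplex. The same holds for every $n$-simplex with algebraic edge lengths that is sufficiently close to the regular one.
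\end{abstract}

\maketitle

\section{Introduction}

Write $\E^n$ for $\R^n$ with its usual distance. A basic problem of Euclidean Ramsey theory is to find, for a given finite configuration, the least dimension in which every two-coloring has a monochromatic congruent copy of it. The first configurations one meets are the regular simplices. Let $\Delta_n$ consist of $n+1$ points at mutual distance $1$. There is no room for $\Delta_n$ in dimension less than $n$, while the pigeonhole principle, applied to $\Delta_{2n}$, shows that dimension $2n$ is enough. For $n=1$ and $n=2$, dimension $n$ is not enough. We prove that these are the only such cases.

\begin{thm}\label{thm:main}
Let $n\ge3$. Every two-coloring of $\E^n$ contains a monochromatic congruent copy of $\Delta_n$.
\end{thm}

Nothing is assumed about the color classes. The planar case goes back to Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{E73,E75}. They noted that half-open strips of width $\sqrt3/2$, colored alternately, avoid $\Delta_2$, and they conjectured that non-equilateral triangles cannot be avoided. Currier, Moore, and Yip \cite{CMY} proved this for three equally spaced points on a line, and Jel\'inek, Kyn\v{c}l, Stola\v{r}, and Valla \cite{JKSV} proved it for polygonal colorings. The difficulty, in the plane and above it, is that a simplex of full dimension is rigid: once all vertices but one have been placed, the last has only two possible positions.

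We write $\E^n\xrightarrow{r}K$ if every $r$-coloring of $\E^n$ contains a monochromatic congruent copy of $K$, and $\ell_m$ for $m$ collinear points with unit gaps. The results closest to ours are these:
\begin{itemize}
\item $\E^3\two T$ for every triangle $T$ (Erd\H{o}s et al.\ \cite{E73})
\item $\E^2\two T$ for right triangles (Shader \cite{Sh}), for $\ell_3$ \cite{CMY}, and for triangles with two sides in the ratio $\sqrt{7/3}$ (Rauch-M\"uller and Sagdeev \cite{RS}, who survey further cases)
\item $\E^4\two K$ for a square $K$ (Cantwell \cite{Ca})
\item $\E^4\two\ell_4$, and every two-coloring of $\E^3$ has a monochromatic copy of either the unit square or one particular non-regular tetrahedron (Hoff, Hu, and Liu \cite{HHL})
\item $\E^2\xrightarrow{5}\ell_2$ (OpenAI \cite{OAI})
\item $\E^n\xrightarrow{r}T$ for every nondegenerate simplex $T$, once $n$ is large in terms of $T$ and $r$ (Frankl and R\"odl \cite{FR}; see \cite{KSZ} for explicit bounds)
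\end{itemize}
We know of no earlier example, for any $n\ge3$, of a nondegenerate $n$-simplex $T$ with $\E^n\two T$.

Our proof covers many other shapes. Call a nondegenerate simplex $K=\{v_0,\dots,v_n\}\subset\E^n$, $n\ge3$, an \emph{iterated pyramid} if each $v_i$ with $i\ge3$ is equidistant from $v_0,\dots,v_{i-1}$. The triangle $v_0v_1v_2$ is arbitrary. Let $\alpha(K)$ be the sum of the dihedral angles of $K$ along the three faces $\{v_j,v_3,\dots,v_n\}$, $j=0,1,2$.

\begin{thm}\label{thm:general}
Let $K\subset\E^n$ be an iterated pyramid with algebraic edge lengths such that $\alpha(K)/\pi$ is irrational. There is $\eta>0$ such that $\E^n\two T$ for every $n$-simplex $T$ whose edge lengths are algebraic and within $\eta$ of the corresponding edge lengths of $K$. In particular, $\E^n\two K$.
\end{thm}

We have $\alpha(\Delta_n)=3\arccos(1/n)$. If this is a rational multiple of $\pi$, then $2/n$ is a sum of two roots of unity, hence an algebraic integer, and so $n\le2$. Thus Theorem~\ref{thm:general} implies Theorem~\ref{thm:main}, which settles the two-color problem for regular simplices.

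\begin{cor}
Let $1\le k\le n$. Then $\E^n\two\Delta_k$ if and only if $(n,k)\ne(1,1),(2,2)$.
\end{cor}
\begin{proof}
For $n\ge3$ use Theorem~\ref{thm:main}. Two vertices of $\Delta_2$ share a color, so $\E^2\two\Delta_1$. Alternating half-open unit intervals and the strips above give the two exceptions.
\end{proof}

In low dimensions the number of colors is best possible as well.

\begin{cor}
For $3\le n\le14$, the least number of colors with which $\E^n$ can be colored without a monochromatic $\Delta_n$ is three.
\end{cor}
\begin{proof}
The first coordinates $t_0,\dots,t_n$ of any copy of $\Delta_n$ satisfy $\sum_{i<j}(t_i-t_j)^2=(n+1)/2$. Put $P=\lfloor(n+1)^2/4\rfloor$ and $w=\sqrt{(n+1)/(2P)}$. The sum is at most $P$ times the square of the range of the $t_i$, and at least $n$ times the square of any gap between consecutive values. Since $P\le4n$, the range is at least $w$ and every gap is at most $2w$. So coloring $x$ by $\lfloor x_1/w\rfloor\bmod3$ avoids $\Delta_n$. Two colors do not suffice, by Theorem~\ref{thm:main}.
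\end{proof}

To handle non-measurable colorings we quote the following result \cite[Theorem 2.3]{OAI}. Let $\F$ be the field of real algebraic numbers. The characters of the discrete group $\F^2$ form a compact group, and a character is called \emph{continuous} if it has the form $z\mapsto e^{i\xi\cdot z}$ with $\xi\in\R^2$.

\begin{thm}[OpenAI]\label{thm:rigid}
If a Borel probability measure on the character group of $\F^2$ is invariant under $SO(2,\F)$ and gives measure zero to the set of continuous characters, then it is the Haar measure.
\end{thm}

Koshelev, Kupavskii, and Voronov \cite{KKV} and Hoff, Hu, and Liu \cite{HHL} have applied this theorem in higher dimensions, and Davies \cite{Da} reduces the chromatic number of $\E^n$, $n\ge4$, to its measurable version by other means. These reductions concern correlations between pairs of points, whereas we must control $n+1$ points at once. On the measurable side, the study of circles centered on a color boundary appears in \cite{Fa,JKSV}, Fourier analysis was applied to two-colored triangles by Shkredov \cite{Shk}, and our induction through spheres is in the spirit of Yamabe and Yujob\^o \cite{YY}. We do not know whether $\E^n\two T$ holds for every nondegenerate $n$-simplex $T$ with $n\ge3$.

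\section{Proof of Theorem \ref{thm:general}}

Fix $K$ as in the theorem and put $\alpha=\alpha(K)$. For $2\le m\le n$ let
\[
K_m=\{v_0,\dots,v_m\},\qquad M_m=\{x\in\E^n:\ |x-v_i|=|v_0-v_i|\text{ for all }i>m\}.
\]
Then $K_m\subset M_m$ and $M_n=\E^n$. For $m<n$, the set $M_m$ is an $m$-dimensional sphere centered in the affine hull of $v_{m+1},\dots,v_n$. As $K$ spans $\E^n$, the vectors from this center to $v_0,\dots,v_m$ are linearly independent. In particular, $K_2$ is a nondegenerate spherical triangle on $M_2$. Its angle $\alpha_j$ at $v_j$ is the dihedral angle of $K$ along $\{v_j,v_3,\dots,v_n\}$, so $\alpha=\alpha_0+\alpha_1+\alpha_2$.

A \emph{copy} of $K_m$ is its image under an isometry $\gamma$ of $M_m$. The words ``random'' and ``almost every'' refer to Haar measure on the isometry group, and all spheres and circles carry the uniform probability measure. For $m\ge3$, the \emph{link} of $x\in M_m$ is the set of points of $M_m$ at distance $|v_0-v_m|$ from $x$. It is congruent to $M_{m-1}$, and given $\gamma v_m=x$, the set $\gamma K_{m-1}$ is a random copy of $K_{m-1}$ in the link of $x$.

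We identify red with $1$ and blue with $-1$. Call a measurable $g:M_m\to[-1,1]$ \emph{admissible} if, for almost every copy $S$ of $K_m$ and all distinct $y,z\in S$,
\begin{equation}\label{eq:adm}
\bigl(g(y)+g(z)\bigr)\prod_{x\in S\setminus\{y,z\}}\bigl(1+g(x)\bigr)\ \le\ 0\ \le\ \bigl(g(y)+g(z)\bigr)\prod_{x\in S\setminus\{y,z\}}\bigl(1-g(x)\bigr).
\end{equation}
When $g$ takes the values $\pm1$, this says exactly that $S$ is not monochromatic. The advantage of this form is that no monomial in \eqref{eq:adm} involves all the vertices, which lets us get around the rigidity of the simplex.

The proof has two parts. In the first we show that every admissible function on $\E^n$ is zero almost everywhere. In the second we construct a nonzero one from a failure of the theorem.

The first part starts on $M_2$, which we identify with the unit sphere. Implied constants depend only on $K$. Write $u=\sum_{\ell\ge0}u_\ell$ for the expansion of $u$ in spherical harmonics, and put $\|u\|_*^2=\sum_\ell(1+\ell)\|u_\ell\|_2^2$. Let $s_j\in(0,\pi)$ be the side of $K_2$ opposite $v_j$, and let $A_ju(x)$ be the average of $u$ over the circle of spherical radius $s_j$ about $x$. The operator $A_j$ multiplies $u_\ell$ by $P_\ell(\cos s_j)$, where $P_\ell$ is the Legendre polynomial, and $|P_\ell(\cos s_j)|\lesssim(1+\ell)^{-1/2}$ by \cite[Theorem 7.3.3]{Sz}. With the Sobolev embedding $H^{1/2}(S^2)\subset L^4(S^2)$, this gives
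\begin{equation}\label{eq:smooth}
\|A_ju\|_4\lesssim\|A_ju\|_*\lesssim\|u\|_2 .
\end{equation}

We also need a consequence of Baker's theorem on linear forms in logarithms \cite[Theorem 3.1]{Ba}: if $\zeta$ is algebraic, has modulus one, and is not a root of unity, then there is $C$ such that $|\zeta^k-1|\ge k^{-C}$ for all integers $k\ge2$. This applies to $\zeta=e^{i\alpha}$. Since $|1+\zeta^k|\ge|\zeta^{2k}-1|/2$, there is a positive integer $B$ such that
\begin{equation}\label{eq:baker}
\sum_{|k|\le L}|1+e^{ik\alpha}|^{-1}\le L^B/4\qquad\text{for all integers }L\ge2.
\end{equation}

\begin{lem}\label{lem:sphere}
There is no admissible function $f:M_2\to\{\pm1\}$.
\end{lem}

\begin{proof}
Suppose that $f$ is one, and put
\[
h=(A_0+A_1+A_2)f,\qquad \kappa(L)=\sum_{\ell>L}\|f_\ell\|_2^2,\qquad V_L=A_0\Bigl|\sum_{\ell>L}f_\ell\Bigr|.
\]
By \eqref{eq:smooth}, $\|h\|_*\lesssim1$ and $\|V_L\|_4^2\lesssim\|V_L\|_*^2\lesssim\kappa(L)$. We will see that $h$ changes sign between the colors, and that the set where $h$ is small is too thin to separate them.

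\smallskip\noindent\emph{Step 1: where $h$ is small, $f$ oscillates on a circle.}
Given $x$, let $y_j(\theta)$ be the point at distance $s_j$ from $x$ in direction $\theta$. With indices modulo $3$, put
\[
F_j(\theta)=f(y_j(\theta)),\qquad D_j(\theta)=F_j(\theta)+F_{j+1}(\theta+\alpha_{j+2}).
\]
The points $x$, $y_j(\theta)$, $y_{j+1}(\theta+\alpha_{j+2})$ form a copy of $K_2$. So, for almost every $x$, we have $f(x)D_j\le0$ almost everywhere. Since $\sum_j\int D_j=2h(x)$, it follows that
\begin{equation}\label{eq:sign}
f(x)h(x)\le0\qquad\text{and}\qquad\sum_j\int|D_j|=2|h(x)|.
\end{equation}
Moreover,
\begin{equation}\label{eq:cycle}
F_0(\theta)+F_0(\theta+\alpha)=D_0(\theta)-D_1(\theta+\alpha_2)+D_2(\theta+\alpha_2+\alpha_0).
\end{equation}
Hence the Fourier coefficients $c_k$ of $F_0$ satisfy $|1+e^{ik\alpha}|\,|c_k|\le2|h(x)|$.

Suppose $|h(x)|\le L^{-B}$. By \eqref{eq:baker}, the function $U(\theta)=\sum_{|k|\le L}c_ke^{ik\theta}$ satisfies $|U|\le1/2$. The restriction $Q$ of $\sum_{\ell\le L}f_\ell$ to the circle $y_0(\theta)$ is a trigonometric polynomial of degree at most $L$, so it is orthogonal to $F_0-U$. Therefore
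\[
\tfrac12\le\int F_0(F_0-U)=\int(F_0-Q)(F_0-U)\le\tfrac32V_L(x).
\]
We have shown that, for almost every $x$ and all integers $L\ge2$,
\begin{equation}\label{eq:osc}
|h(x)|\le L^{-B}\quad\Longrightarrow\quad V_L(x)\ge\tfrac13 .
\end{equation}
In particular, $\{|h|\le L^{-B}\}$ has measure at most $81\|V_L\|_4^4\lesssim\kappa(L)^2$.

\smallskip\noindent\emph{Step 2: $\kappa$ decays quickly.}
Let $N\ge2$ and $r=1-1/N$. Choose a random pair $(x,x')$ whose density is the Poisson kernel $\sum_\ell(2\ell+1)r^\ell P_\ell(x\cdot x')$. Both points are uniform, and
\[
\Ex|u(x)-u(x')|^2=2\sum_\ell(1-r^\ell)\|u_\ell\|_2^2 .
\]
For $u=f$ this shows that $f(x)\ne f(x')$ with probability at least $\kappa(N)/4$. For $u=h$ the right side is $O(1/N)$, since $1-r^\ell\le\ell/N$. If $f(x)\ne f(x')$, then $|h(x)|\le|h(x)-h(x')|$ by \eqref{eq:sign}. Step 1 and Markov's inequality now give
\[
\kappa(N)\lesssim\kappa(L)^2+L^{2B}/N .
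\]
Put $d=2B+2$ and $q(L)=\kappa(L)+1/L$. Taking $N=L^d$, we get $q(L^d)\le Cq(L)^2$ for some $C\ge1$. As $q(L)\to0$, we may choose $L_0\ge2$ with $Cq(L_0)\le1/2$. For $L_k=L_0^{d^k}$, induction gives
\begin{equation}\label{eq:decay}
q(L_k)\le Cq(L_k)\le2^{-2^k}.
\end{equation}

\smallskip\noindent\emph{Step 3: a random great circle has one color.}
Fix an integer $a$ with $2^a>d$, and set $t=L_k^{-B}$, $N=L_{ak}$, and $\eps=N^{-2}$. By \eqref{eq:decay}, as $k\to\infty$,
\begin{equation}\label{eq:scales}
q(N)=o(t^2)\qquad\text{and}\qquad\kappa(L_k)\log(1/\eps)=o(1).
\end{equation}
Let $c:\R/2\pi\mathbb Z\to M_2$ be a uniformly random great circle, parametrized by arc length. Since $1-P_\ell(\cos\theta)\lesssim\min(1,\ell^2\theta^2)$, for $|s-s'|\le\eps$ we have
\[
\Ex|h(c(s))-h(c(s'))|^2\lesssim\sum_{\ell\ge1}\frac{\min(1,\ell^2\eps^2)}{\ell}\|f_\ell\|_2^2\le N\eps^2+\eps\kappa(N)=\eps q(N).
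\]
So, by \eqref{eq:scales}, with probability $1-o(1)$,
\begin{equation}\label{eq:jump}
\iint_{|s-s'|\le\eps}|h(c(s))-h(c(s'))|^2\,ds\,ds'<\eps^2t^2/4 .
\end{equation}

Next let $b_j$ be the Fourier coefficients of $V_{L_k}\circ c$. Spherical harmonics of different degrees make uncorrelated contributions to $b_j$, by Schur orthogonality, and degree $\ell$ contributes only when $|j|\le\ell$. Hence $\Ex\sum_j(1+|j|)|b_j|^2\le\|V_{L_k}\|_*^2\lesssim\kappa(L_k)$. By Cauchy--Schwarz, the average of $V_{L_k}\circ c$ over any interval of length $\eps$ is at most
\[
\sum_j|b_j|\min\Bigl(1,\frac2{|j|\eps}\Bigr)\lesssim\Bigl(\log(1/\eps)\sum_j(1+|j|)|b_j|^2\Bigr)^{1/2}.
\]
By \eqref{eq:scales}, with probability $1-o(1)$ all these averages are less than $1/6$.

Suppose that this and \eqref{eq:jump} both hold, and that $f\circ c$ has mean zero on some interval $I$ of length $\eps$. Almost surely, \eqref{eq:sign} and \eqref{eq:osc} hold at almost every point of the circle. By \eqref{eq:osc}, the set of $s\in I$ with $|h(c(s))|>t$ has length at least $\eps/2$. For each such $s$, half of the $s'\in I$ have the opposite color, and these satisfy $|h(c(s))-h(c(s'))|>t$ by \eqref{eq:sign}. This contradicts \eqref{eq:jump}.

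Thus, with probability $1-o(1)$, the continuous function $s\mapsto\eps^{-1}\int_s^{s+\eps}f\circ c$ has constant sign. Almost surely this happens for infinitely many $k$. These functions converge to $f\circ c$ in $L^1$, so $f$ is almost everywhere constant on almost every great circle. Then $f(x)=f(x')$ for almost every pair $(x,x')$, and $f$ is not admissible.
\end{proof}

Values strictly between $-1$ and $1$ are easier to deal with.

\begin{lem}\label{lem:fractional}
Let $2\le m\le n$. If none of $M_2,\dots,M_m$ carries an admissible function with values $\pm1$, then every admissible function on $M_m$ is zero almost everywhere.
\end{lem}

\begin{proof}
We use induction on $m$. For $m=2$, let the link of $x$ mean the circle of radius $s_0$ about $x$. Let $g$ be admissible. By hypothesis, $Z=\{|g|<1\}$ has positive measure.

We claim that $g=0$ almost everywhere on the link of almost every $x\in Z$. Indeed, the factors $1\pm g(x)$ are positive and can be cancelled from \eqref{eq:adm}. For $m\ge3$ this shows that $g$ is admissible on the link, and induction applies. For $m=2$ it shows that $D_0=D_1=D_2=0$, in the notation of Step 1 with $g$ in place of $f$. Then \eqref{eq:cycle} gives $(1+e^{ik\alpha})c_k=0$ for all $k$, so $F_0=0$.

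The relation ``$y$ is in the link of $x$'' is symmetric, so the claim implies $\one_Z(x)=\one_Z(y)$ for almost every such pair. After two random steps from a point to its link, the position has a density that is positive near the starting point. Hence $\one_Z(x)=\one_Z(x')$ for almost all sufficiently close $x,x'$. Since $M_m$ is connected, $Z$ has full measure, and the claim gives $g=0$.
\end{proof}

To go up in dimension we need some notation. Let $3\le m\le n$, and let $Au(x)$ be the average of $u$ over the link of $x$. For Borel $u:M_m\to[0,1]$, let $Ru(x)$ be the expectation of $\prod_{y\in S}u(y)$, where $S$ is a random copy of $K_{m-1}$ in the link of $x$. The operator $R$ commutes with isometries, and
\begin{equation}\label{eq:lip}
|Ru-Ru'|\le mA|u-u'|.
\end{equation}
If $u$ is the indicator of the red set of a Borel coloring, put
\begin{equation}\label{eq:rb}
r=Ru,\qquad b=R(1-u),\qquad\mu=ur+(1-u)b .
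\end{equation}
Then $\mu(x)$ is the probability that $\gamma K_m$ is monochromatic, given $\gamma v_m=x$. Any measurable coloring may be made Borel by changing it on a null set.

\begin{lem}\label{lem:margin}
For $2\le m<n$ there is $\delta_m>0$ such that, in every measurable two-coloring of $M_m$, a random copy of $K_m$ is monochromatic with probability at least $\delta_m$.
\end{lem}

\begin{proof}
First let $m=2$. Suppose that the probability tends to zero along colorings $f_i$, which we may assume converge weakly in $L^2$ to some $g:M_2\to[-1,1]$. Let $x,y,z$ be the vertices of a random copy. Each $A_j$ is compact, so for continuous $\chi,\chi'$ we have $\langle\chi f_i,A_j(\chi'f_i)\rangle\to\langle\chi g,A_j(\chi'g)\rangle$. The products $\chi(x)\chi'(y)$ span a dense set of functions of $(x,y)$. Hence $f_i(x)f_i(y)\to g(x)g(y)$ weakly, and likewise for the other two pairs. We may therefore pass to the limit in \eqref{eq:adm}, and $g$ is admissible. By Lemmas \ref{lem:sphere} and \ref{lem:fractional}, $g=0$. So the expectation of
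\[
f_i(x)f_i(y)+f_i(y)f_i(z)+f_i(z)f_i(x)
\]
tends to $0$. But this sum equals $-1$ unless the copy is monochromatic, a contradiction.

Now let $m\ge3$ and $\delta=\delta_{m-1}$. In the notation \eqref{eq:rb} we have $r+b\ge\delta$, and we must bound $\int\mu$ from below. For a rotation $\rho$ of $M_m$, put $w=|u-u\circ\rho|$ and $a(\rho)=\int w$. If $x$ is red and $\rho x$ is blue, then by \eqref{eq:lip},
\[
\delta\le r(x)+b(x)\le r(x)+b(\rho x)+mAw(x)=\mu(x)+\mu(\rho x)+mAw(x).
\]
The same final bound holds if $x$ is blue and $\rho x$ is red. Integrating over $\{w=1\}$ gives $\delta a(\rho)\le2\int\mu+m\langle w,Aw\rangle$.

The eigenvalue of $A$ on spherical harmonics of degree $\ell$ tends to zero as $\ell\to\infty$. So $A$ is the sum of an operator with a bounded kernel and an operator of norm at most $\delta/(2m)$. It follows that
\[
\tfrac\delta2\,a(\rho)\le2\int\mu+Ca(\rho)^2,
\]
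where $C$ does not depend on $\rho$ or the coloring. Fix $a_0>0$ with $Ca_0\le\delta/4$ and $(m+1)a_0\le1/2$. If $a(\rho)=a_0$ for some $\rho$, then $\int\mu\ge\delta a_0/8$. Otherwise $a(\rho)<a_0$ for all $\rho$, because $a$ is continuous on the connected group $SO(m+1)$ and vanishes at the identity. Let $p\le1/2$ be the measure of the smaller color class. Averaging over $\rho$ gives $p\le2p(1-p)\le a_0$, so $\int\mu\ge1-(m+1)p\ge1/2$.
\end{proof}

\begin{lem}\label{lem:space}
Every admissible function on $\E^n$ is zero almost everywhere.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:fractional} and \ref{lem:margin}, it suffices to rule out an admissible $f:\E^n\to\{\pm1\}$. For such an $f$, use \eqref{eq:rb} with $m=n$, and let $\delta=\delta_{n-1}$. We have $r+b\ge\delta$ and $\mu=0$, so $s=b-r$ satisfies $fs\ge\delta$ almost everywhere.

Let $Q$ be an axis-parallel cube, and let $Q'$ be a cube containing the links of all points of $Q$. Choose continuous $u_i:\E^n\to[0,1]$ converging to $u$ in $L^2(Q')$. The functions $s_i=R(1-u_i)-Ru_i$ are continuous, and by \eqref{eq:lip},
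\[
|s-s_i|\le2nw_i\ \text{ on }Q,\qquad\text{where }w_i=A(\one_{Q'}|u-u_i|).
\]
The Fourier transform of the uniform measure on a sphere is $O(|\xi|^{-(n-1)/2})$. Since $n\ge3$, both $w_i$ and $\nabla w_i$ tend to zero in $L^2(\R^n)$. On a line we have $\|w\|_\infty^2\le\|w\|_2^2+\|w'\|_2^2$. So, along a subsequence, $w_i\to0$ in $L^\infty$ on almost every axis-parallel line.

On the intersection of almost any such line with $Q$, we get $fs_i\ge\delta/2$ almost everywhere for large $i$. The continuous function $s_i$ then has no zero on this segment, so $f$ is almost everywhere constant on it. This holds in each coordinate direction and for every $Q$. Hence $f$ is almost everywhere constant, a contradiction.
\end{proof}

We turn to the second part of the proof. As in \cite{OAI}, we replace an arbitrary coloring by a random coloring of the algebraic points. The next lemma is a variant of the plane-by-plane averaging in \cite{KKV,HHL}. We deduce it from Theorem~\ref{thm:rigid} in Appendix~\ref{app:average}.

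\begin{lem}\label{lem:average}
Suppose that some two-coloring of $\E^n$ has no monochromatic copy of a finite set $T$. Then there are a random coloring $f:\F^n\to\{\pm1\}$ with no monochromatic copy of $T$, and a continuous $\psi:\R^n\to\R$, such that $\Ex f(x)f(y)=\psi(x-y)$ for all distinct $x,y\in\F^n$.
\end{lem}

Let $T=\{x_1,\dots,x_{n-1},p_0,p_1\}$ be a nondegenerate labelled simplex. Call a measurable $g:\E^n\to[-1,1]$ \emph{$T$-admissible} if \eqref{eq:adm} holds for almost every copy $S$ of $T$. To keep $g$ away from zero we use a fan of copies of $T$. For $k\ge1$, let $p_{k+1}$ be the mirror image of $p_{k-1}$ in the hyperplane through $x_1,\dots,x_{n-1},p_k$. Each $\{x_1,\dots,x_{n-1},p_k,p_{k+1}\}$ is a copy of $T$. The point $p_{2k}$ is obtained by rotating $p_0$ about the face $\{x_1,\dots,x_{n-1}\}$ through $2k$ times the dihedral angle along that face. With $N=2^n$, define
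\[
W_T(g)=\Bigl(1+\sum_{k=0}^{2N-1}\bigl(g(p_k)+g(p_{k+1})\bigr)\Bigr)\prod_{j=1}^{n-1}\frac{1+g(x_j)}2\ -\ \frac1{N^2}\sum_{\substack{1\le k,l\le N\\k\ne l}}g(p_{2k})g(p_{2l}).
\]
Note that $W_T(0)=2/N$. Fix a continuous, compactly supported probability density $\Psi_0$ on the isometry group of $\E^n$.

\begin{lem}\label{lem:transfer}
Suppose that $T\subset\F^n$ and that some two-coloring of $\E^n$ has no monochromatic copy of $T$. Then there is a $T$-admissible function $g$ with
\begin{equation}\label{eq:nonzero}
\int W_T(g\circ\gamma)\Psi_0(\gamma)\,d\gamma\le\frac1N .
\end{equation}
\end{lem}

\begin{proof}
Take $f$ and $\psi$ from Lemma~\ref{lem:average}. For each $x\in\E^n$ choose distinct points $y_1,y_2,\dots$ of $\F^n$ converging to $x$. The inner product of $k^{-1}\sum_{i\le k}f(y_i)$ and $l^{-1}\sum_{i\le l}f(y_i)$ tends to $\psi(0)$ as $k,l\to\infty$, because the diagonal terms are negligible. So these averages converge in $L^2$ to a random variable $g(x)\in[-1,1]$. In the same way,
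\[
\Ex g(x)g(x')=\psi(x-x'),\qquad\Ex g(x)f(y)=\psi(x-y)\qquad(x,x'\in\E^n,\ y\in\F^n).
\]
Thus $x\mapsto g(x)$ is continuous in $L^2$, and the bounded random variables $f(y)-g(y)$, $y\in\F^n$, are pairwise orthogonal. Consequently
\begin{equation}\label{eq:weak}
f(y_i)\to g(x)\text{ weakly in $L^2$ whenever distinct points $y_i\in\F^n$ converge to $x$.}
\end{equation}

This gives a replacement principle. Let $Y$ be a bounded random variable, let $c,c_0,\dots,c_{2N}$ be constants, and let $\omega$ be a continuous function on the isometry group. Suppose that
\begin{equation}\label{eq:replace}
\Ex\Bigl[Y\Bigl(c+\sum_kc_kf(\gamma p_k)\Bigr)\prod_j\bigl(1+f(\gamma x_j)\bigr)\Bigr]\le\omega(\gamma)
\end{equation}
for every isometry $\gamma$ of $\F^n$. We claim that the same holds with $g$ in place of $f$, for every isometry of $\E^n$. Apply \eqref{eq:replace} to $\gamma\rho$, where $\rho$ runs through algebraic rotations about the affine hull of $x_1,\dots,x_{n-1}$, with distinct angles tending to zero. These fix every $x_j$ and move every $p_k$. By \eqref{eq:weak}, in the limit each $f(\gamma p_k)$ is replaced by $g(\gamma p_k)$. Next, for $j=1,\dots,n-1$ in turn, do the same with rotations about the affine hull of $p_0$ and the $x_i$ with $i\ne j$. These fix those $x_i$ and move $x_j$. The terms involving $g$ converge in norm, so \eqref{eq:weak} replaces $f(\gamma x_j)$ by $g(\gamma x_j)$. Finally, the isometries of $\F^n$ are dense among those of $\E^n$, and the claim follows by continuity.

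We use the principle twice. First, since $f$ has no red copy of $T$, \eqref{eq:replace} holds with the linear form $f(\gamma p_0)+f(\gamma p_1)$, any $Y\ge0$, and $\omega=0$. Hence, for each copy of $T$, the left inequality in \eqref{eq:adm} holds almost surely for the pair $\gamma p_0,\gamma p_1$. Relabelling $T$ and exchanging the colors gives all of \eqref{eq:adm}.

Second, $W_T(f\circ\gamma)\le1/N$ for every isometry $\gamma$ of $\F^n$. To see this, put $\bar f=N^{-1}\sum_{k=1}^Nf(\gamma p_{2k})$, so that the subtracted term of $W_T(f\circ\gamma)$ is $\bar f^{\,2}-1/N$. The first term is zero unless all $\gamma x_j$ are red. If they are, each $f(\gamma p_k)+f(\gamma p_{k+1})$ is $0$ or $-2$. So the first term is negative unless the colors of the $\gamma p_k$ alternate, in which case it equals $1=\bar f^{\,2}$. Taking expectations gives an instance of \eqref{eq:replace} with $Y=2^{1-n}$ and
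\[
\omega(\gamma)=\frac1N+\frac1{N^2}\sum_{k\ne l}\psi(\gamma p_{2k}-\gamma p_{2l}).
\]
It follows that $\Ex W_T(g\circ\gamma)\le1/N$ for every $\gamma$.

Being continuous in $L^2$, the random function $g$ has a jointly measurable modification with values in $[-1,1]$. By Fubini's theorem, it is $T$-admissible almost surely and satisfies \eqref{eq:nonzero} with positive probability.
\end{proof}

Our last lemma lets the simplex vary. It is proved in Appendix~\ref{app:limit}.

\begin{lem}\label{lem:limit}
Let $a_1,\dots,a_s\in\E^n$ be affinely independent, where $s\le n$, and let $a_j^i\to a_j$ as $i\to\infty$. Let $g_i:\E^n\to[-1,1]$ converge to $g$ in the weak-$*$ topology of $L^\infty$. Then, for every continuous, compactly supported function $\Psi$ on the isometry group,
\[
\int\Psi(\gamma)\prod_{j=1}^sg_i(\gamma a_j^i)\,d\gamma\longrightarrow\int\Psi(\gamma)\prod_{j=1}^sg(\gamma a_j)\,d\gamma .
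\]
\end{lem}

We can now finish the proof of Theorem~\ref{thm:general}. If it fails, there are simplices $T_i$, each avoided by some two-coloring, whose edge lengths are algebraic and converge to those of $K$. Using Gram--Schmidt coordinates, we may assume that $T_i\subset\F^n$ and that the vertices of $T_i$ converge to those of $K$. One of $\alpha_0,\alpha_1,\alpha_2$ is an irrational multiple of $\pi$. Label $K$ so that this is the dihedral angle along $\{x_1,\dots,x_{n-1}\}$, and label the $T_i$ accordingly. The points $p_{2k}$ of the fan of $K$ are then distinct.

Lemma~\ref{lem:transfer} gives $T_i$-admissible functions $g_i$ satisfying \eqref{eq:nonzero}. Pass to a subsequence with a weak-$*$ limit $g$. Every monomial in \eqref{eq:adm} and in $W_K$ involves at most $n$ points, and these are affinely independent. By Lemma~\ref{lem:limit}, $g$ is therefore $K$-admissible and satisfies \eqref{eq:nonzero} with $T=K$. But $g=0$ almost everywhere by Lemma~\ref{lem:space}, so the left side of \eqref{eq:nonzero} equals $2/N$. This contradiction proves the theorem. \qed

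\begin{thebibliography}{99}

\bibitem{Ba}
A.~Baker.
\newblock {\em Transcendental number theory}.
\newblock Cambridge University Press, 1975.

\bibitem{Ca}
K.~Cantwell.
\newblock Finite Euclidean Ramsey theory.
\newblock {\em J. Combin. Theory Ser. A}, 73:273--285, 1996.

\bibitem{CMY}
G.~Currier, K.~Moore, and C.~H. Yip.
\newblock Any two-coloring of the plane contains monochromatic 3-term arithmetic progressions.
\newblock {\em Combinatorica}, 44(6):1367--1380, 2024.

\bibitem{Da}
J.~Davies.
\newblock Measurable obstructions for unmeasurable colourings, 2026.
\newblock arXiv:2610.12301.

\bibitem{E73}
P.~Erd\H{o}s, R.~L. Graham, P.~Montgomery, B.~L. Rothschild, J.~Spencer, and E.~G. Straus.
\newblock Euclidean Ramsey theorems. I.
\newblock {\em J. Combin. Theory Ser. A}, 14:341--363, 1973.

\bibitem{E75}
P.~Erd\H{o}s, R.~L. Graham, P.~Montgomery, B.~L. Rothschild, J.~Spencer, and E.~G. Straus.
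\newblock Euclidean Ramsey theorems. III.
\newblock In {\em Infinite and finite sets}, Colloq. Math. Soc. J\'anos Bolyai 10, pages 559--583. North-Holland, 1975.

\bibitem{Fa}
K.~J. Falconer.
\newblock The realization of distances in measurable subsets covering $\R^n$.
\newblock {\em J. Combin. Theory Ser. A}, 31:184--189, 1981.

\bibitem{FR}
P.~Frankl and V.~R\"odl.
\newblock A partition property of simplices in Euclidean space.
\newblock {\em J. Amer. Math. Soc.}, 3:1--7, 1990.

\bibitem{HHL}
R.~Hoff, G.~Hu, and Y.~Liu.
\newblock Euclidean Ramsey theory for lines and finite configurations, 2026.
\newblock arXiv:2611.14131.

\bibitem{JKSV}
V.~Jel\'inek, J.~Kyn\v{c}l, R.~Stola\v{r}, and T.~Valla.
\newblock Monochromatic triangles in two-colored plane.
\newblock {\em Combinatorica}, 29(6):699--718, 2009.

\bibitem{KKV}
M.~Koshelev, A.~Kupavskii, and V.~Voronov.
\newblock Ordinary and measurable colorings of Euclidean three-space, 2026.
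\newblock arXiv:2610.18907.

\bibitem{KSZ}
A.~Kupavskii, A.~Sagdeev, and D.~Zakharov.
\newblock Cutting corners, 2022.
\newblock arXiv:2211.17150.

\bibitem{OAI}
OpenAI.
\newblock The Euclidean plane is not five-colorable.
\newblock Preprint, September 2026. \url{https://github.com/openai/math}.

\bibitem{RS}
T.~Rauch-M\"uller and A.~Sagdeev.
\newblock Monochromatic or rainbow triangles in the triangular lattice, 2026.
\newblock arXiv:2611.13066.

\bibitem{Sh}
L.~E. Shader.
\newblock All right triangles are Ramsey in $E^2$!
\newblock {\em J. Combin. Theory Ser. A}, 20(3):385--389, 1976.

\bibitem{Shk}
I.~D. Shkredov.
\newblock On some problems of Euclidean Ramsey theory.
\newblock {\em Anal. Math.}, 41(4):299--310, 2015.

\bibitem{Sz}
G.~Szeg\H{o}.
\newblock {\em Orthogonal polynomials}.
\newblock American Mathematical Society, fourth edition, 1975.

\bibitem{YY}
H.~Yamabe and Z.~Yujob\^o.
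\newblock On the continuous function defined on a sphere.
\newblock {\em Osaka Math. J.}, 2:19--22, 1950.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:average}}\label{app:average}

The two-colorings of $\F^n$ with no monochromatic copy of $T$ form a nonempty compact metrizable space, on which the isometries of $\F^n$ act. The translations form an abelian group, so this space carries a translation-invariant probability measure $P$. For any such $P$, the function $\varphi_P(z)=\Ex f(0)f(z)$ is positive definite. By Bochner's theorem it equals $\widehat\nu(z)=\int\chi(z)\,d\nu(\chi)$ for a probability measure $\nu$ on the compact character group of $\F^n$.

Say that $P$ is \emph{$k$-good} if $\varphi_P=\widehat\tau+\widehat\lambda$ for finite positive measures $\tau,\lambda$ such that
\begin{itemize}
\item $\tau$-almost every character is continuous on $\F^k\times\{0\}$, and
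\item $\widehat\lambda$ vanishes outside a finite union $U$ of proper linear subspaces.
\end{itemize}
Every $P$ is $0$-good, and a $k$-good measure is also $(k-1)$-good. For $1\le k<n$, we turn a $(k-1)$-good measure into a $(k+1)$-good one.

Let $H\subset\F^n$ be the plane spanned by the $k$th and $(k+1)$st coordinate vectors. Let $\Gamma=SO(2,\F)$ act on $H$ by rotations and trivially on $H^\perp$. This is a countably infinite abelian group. Average the images of $P,\tau,\lambda$ over a F\o lner sequence of $\Gamma$, and take weak limits $P',\tau',\lambda'$ along a common subsequence. Then $P'$ is translation-invariant, $\tau'$ is $\Gamma$-invariant, and $\varphi_{P'}=\widehat{\tau'}+\widehat{\lambda'}$.

The group $\Gamma$ fixes $\F^{k-1}\times\{0\}$ pointwise, so the restriction of a character to this subspace has the same distribution under $\tau'$ as under $\tau$. If $z\notin U$, then either $\Gamma$ fixes $z$, or the points $\gamma z$ are distinct and lie on a circle through $z$. Such a circle meets each subspace not containing $z$ at most twice. In both cases $\widehat{\lambda'}(z)=0$.

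Write $\tau'=\tau''+\lambda''$, where $\tau''$ is the part carried by the characters that are continuous on $H$. Both parts are $\Gamma$-invariant. By Theorem~\ref{thm:rigid}, the image of $\lambda''$ under restriction to $H$ is a multiple of Haar measure, so $\widehat{\lambda''}=0$ on $H\setminus\{0\}$. Let $z\notin H^\perp$. For distinct $\gamma,\gamma'\in\Gamma$ we have $\gamma z-\gamma'z\in H\setminus\{0\}$. The unimodular functions $\chi\mapsto\chi(\gamma z)$ are therefore pairwise orthogonal in $L^2(\lambda'')$. They all have integral $\widehat{\lambda''}(z)$, which must be zero by Bessel's inequality. So the measures $\tau''$ and $\lambda'+\lambda''$, with the set $U\cup H^\perp$, show that $P'$ is $(k+1)$-good.

We thus obtain an $n$-good measure $P$. For it, $|\widehat\tau(z)-\widehat\tau(z')|\le\int|\chi(z-z')-1|\,d\tau$ tends to zero with $z-z'$, by dominated convergence. So $\widehat\tau$ extends to a continuous function $\psi$ on $\R^n$. Enumerate $\F^n\setminus\{0\}$. Since $SO(n,\F)$ is dense in $SO(n)$, there are $\gamma_i\in SO(n,\F)$ tending to the identity such that $\gamma_i$ sends the first $i$ vectors outside $U$. If $f$ has law $P$, take a weak limit point of the laws of $f\circ\gamma_i$. Under this limit, the correlation between the colors of distinct $x,y\in\F^n$ is
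\[
\lim_{i\to\infty}\bigl(\widehat\tau+\widehat\lambda\bigr)\bigl(\gamma_i(x-y)\bigr)=\psi(x-y).
\]
In particular $\psi$ is real. \qed

\section{Proof of Lemma \ref{lem:limit}}\label{app:limit}

Put $w_i=g_i-g$. Haar measure on the isometry group is invariant on both sides. We first show that, if $a^i\to a$ and $b^i\to b\ne a$, then
\begin{equation}\label{eq:pair}
\int\Psi(\gamma)w_i(\gamma a^i)w_i(\gamma b^i)\,d\gamma\longrightarrow0 .
\end{equation}
Nothing changes if $\Psi$ is replaced by a uniformly convergent sequence with a common compact support. After a change of variables we may therefore assume that $a^i=0$ and $b^i=(t_i,0,\dots,0)$, where $t_i\to t>0$. The integral becomes
\[
\iint\Psi_1(x,e)w_i(x)w_i(x+t_ie)\,d\sigma(e)\,dx,
\]
where $\sigma$ is the uniform measure on the unit sphere and $\Psi_1$ is continuous with compact support. By the Stone--Weierstrass theorem we may take $\Psi_1(x,e)=\chi(x)\chi'(x+te)$ with $\chi,\chi'$ real, continuous, and compactly supported, and we may then replace $t$ by $t_i$. Up to a constant, the integral is now
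\[
\int\overline{\widehat{\chi w_i}(\xi)}\;\widehat{\chi'w_i}(\xi)\;\widehat\sigma(t_i\xi)\,d\xi .
\]
The first two factors are bounded in $L^2$ and in $L^\infty$, and tend to zero pointwise. Since $\widehat\sigma$ vanishes at infinity, \eqref{eq:pair} follows.

Now consider the lemma. Approximating $g$ by continuous functions shows that $g(\gamma a_j^i)\to g(\gamma a_j)$ locally in $L^1(d\gamma)$. By telescoping and relabelling, it remains to prove that
\[
I_i=\int\Psi(\gamma)G_i(\gamma)w_i(\gamma a_1^i)\,d\gamma\longrightarrow0
\]
whenever $|G_i|\le1$ and $G_i(\gamma)$ depends only on $\gamma a_2^i,\dots,\gamma a_s^i$. Adding fixed points if necessary, we may assume $s=n$. For large $i$, let $\rho^i_\theta$ be the rotation through $\theta$ about the affine hull of $a_2^i,\dots,a_n^i$, oriented so that it converges as $i\to\infty$. The limiting axis does not contain $a_1$. Since $G_i(\gamma\rho^i_\theta)=G_i(\gamma)$,
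\[
I_i=\int G_i(\gamma)\Bigl(\frac1{2\pi}\int_0^{2\pi}\Psi(\gamma\rho^i_\theta)\,w_i(\gamma\rho^i_\theta a_1^i)\,d\theta\Bigr)d\gamma .
\]
The integrand is supported in a fixed compact set. By Cauchy--Schwarz, $|I_i|^2$ is at most a constant times
\[
\int_0^{2\pi}\!\!\int_0^{2\pi}\Bigl|\int\Psi(\gamma\rho^i_\theta)\overline{\Psi(\gamma\rho^i_{\theta'})}\,w_i(\gamma\rho^i_\theta a_1^i)\,w_i(\gamma\rho^i_{\theta'}a_1^i)\,d\gamma\Bigr|\,d\theta\,d\theta' .
\]
For $\theta\not\equiv\theta'\pmod{2\pi}$ the inner integral tends to zero by \eqref{eq:pair}. Dominated convergence gives $I_i\to0$. \qed

\end{document}
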